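# Coulomb's law for arbitrary holes in the dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ciucu's electrostatic conjecture: the correlation of finitely many distant holes in a sea of lozenges is asymptotically the product of their individual correlations and the Coulomb factor $\prod|x_i-x_j|^{q_iq_j/2}$. The holes may have any shapes, charges and positions. The theorem holds on every doubly periodic planar bipartite graph in the liquid phase, with a uniform and nearly optimal error term. The correlation of a hole is positive exactly when its complement has a perfect matching. On the honeycomb lattice we evaluate the correlation of every triangle and every fern.

## 1. Introduction

### Setting

Let $\mathcal G$ be a connected simple bipartite plane graph with positive edge weights. Its drawing, colours and weights are invariant under a lattice $\Lambda$ of translations, and $\mathcal G/\Lambda$ is finite with equally many black and white vertices. The letters $b$ and $w$ denote black and white vertices.

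Fix a periodic Kasteleyn matrix $K$. Thus $K(w,b)$ is $\pm$ the weight of the edge $wb$, and the signs around a face of degree $2k$ have product $(-1)^{k+1}$. For $\theta$ in the torus dual to $\Lambda$, call $f$ *$\theta$-periodic* if $f(\cdot+v)=e^{i\theta\cdot v}f$ for $v\in\Lambda$. Let $K_\theta$ be the finite matrix by which $K$ acts on such functions, and put $P(\theta)=\det K_\theta$. We assume:

**(L)** Either $P$ has exactly two zeros $\pm\theta_0$, and $|P(\theta_0+\xi)|\asymp|\xi|$ for small $\xi$; or (the *nodal case*) $P$ has exactly one zero $\theta_0$, with $|P(\theta_0+\xi)|\asymp|\xi|^2$ and $\dim\ker K_{\theta_0}=2$.

This is the description of the liquid phase in [KOS, KLRR], and we take it as the definition. Apply a linear map to the drawing so that the leading term of $|P(\theta_0+\xi)|$ is rotation invariant, and identify the plane with $\mathbb C$. For the uniform honeycomb and square lattices this is the usual drawing.

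A *hole* is any finite set $O$ of vertices. Its *charge* $q(O)$ is its number of white vertices minus its number of black vertices. It is *tileable* if $\mathcal G\setminus O$ has a perfect matching. Let $Z$ denote the weighted number of perfect matchings, and let $T_N=\mathcal G/N\Lambda$. Following [C2, CF], the *correlation* of a hole of charge zero is
$$\omega(O)=\lim_{N\to\infty}Z(T_N\setminus O)/Z(T_N).\tag{1.1}$$
For charged holes, fix a white vertex $m_+$ and a black vertex $m_-$ that are tileable one-point holes (they exist, by §6). If $\pm q(O)>0$, define recursively, with $x\to\infty$ in $\Lambda$,
$$\omega(O)=c_0^{-1}\lim|x|^{|q(O)|/2}\,\omega(O\cup\{m_\mp+x\}),\qquad c_0^2=\lim|x|^{1/2}\,\omega(\{m_+,m_-+x\}).\tag{1.2}$$

### Previous results

Fisher and Stephenson [FS] introduced the correlation of two monomers on $\mathbb Z^2$. Ciucu [C2, Conjecture 1] conjectured the leading term of (1.3) below for arbitrary holes in the honeycomb lattice; see also [CF, §3]. The best results known to me are these.

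- Ciucu proved it for triangles of even side and certain linear unions of triangles of side two [C3]. He extended the even theory to generic liquid phases of periodic graphs [C7].
- With other boundary conditions, he treated symmetric configurations with one odd hole [C1], and defects along a diagonal of $\mathbb Z^2$ [C5].
- Dubédat [D] proved the Coulomb asymptotics for balanced families of monomers on $\mathbb Z^2$, and on superpositions of an isoradial graph with its dual. The honeycomb is not such a graph.
- Ciucu and Fischer [CF] treated a symmetric family with three odd holes, conditionally on an enumeration conjecture. They predicted the constants for triangles and bowties.

The ferns of [C6] were discovered by computing correlations. That paper evaluates ratios of their correlations, normalized by hexagons.

### New results

**Theorem A.** *Assume (L). The limits (1.1) and (1.2) exist, and $\omega(O)>0$ if and only if $O$ is tileable. Let $O_1,\dots,O_n$ be any holes, with charges $q_1,\dots,q_n$, and let $\varepsilon>0$. Uniformly over $x_1,\dots,x_n\in\Lambda$ with $R=\min_{i\ne j}|x_i-x_j|$ sufficiently large,*
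$$\omega\Big(\bigcup_j(O_j+x_j)\Big)=\prod_j\omega(O_j)\prod_{i<j}|x_i-x_j|^{q_iq_j/2}\,\big(1+O(R^{-1+\varepsilon})\big).\tag{1.3}$$

The distances need not be comparable. The error cannot in general be $o(R^{-1})$, since changing the reference point of a hole changes the right side by that order.

We also obtain the electric field, which was known for the even honeycomb holes of [C4].

**Theorem B.** *In Theorem A, let the holes be tileable with total charge zero. Let $wb$ be an edge at large distance $d$ from the holes. Its limiting probability in a random perfect matching of the torus with holes is*
$$K(w,b)K^{-1}(b,w)-\operatorname{Re}\Big(V(w)K(w,b)U(b)\sum_j\frac{q_j}{2(b-x_j)}\Big)+O(d^{-2+\varepsilon}),$$
*where $U,V,K^{-1}$ are as in Lemma 2.1.*

For the honeycomb, regard vertices as the unit triangles of the triangular lattice. A *fern* [C6] is a string of triangles whose bases are consecutive intervals of one lattice line, pointing alternately up and down. A single triangle is a fern. Let $\mathsf G$ be the Barnes function.

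**Theorem C.** *Let a fern have total width $L$. Let $X$ and $Y$ be the positions of the unit segments in the bases of its up-pointing and down-pointing lobes, respectively. Its correlation is*
$$\frac{3^{L^2/8}}{(2\pi)^{L/2}}\;\mathsf G\Big(1+\frac L2\Big)^2\prod_{x\in X,\,y\in Y}\frac1{|x-y|}.$$

This proves the values predicted in [CF]. In particular, two opposite monomers at distance $r$, in any direction, have correlation asymptotic to $\frac{3^{1/4}}{2\pi}\mathsf G(3/2)^4\,r^{-1/2}$. Dividing the formula for lobes $a,b,c$ by the formula for lobes $a+c,b$ gives the number of plane partitions in an $a\times b\times c$ box, as in [C6]. We work with (1.1)–(1.2) throughout, and do not study the hexagon normalization for general holes.

### Method

An odd hole makes the Kasteleyn operator two-valued. We construct an approximate inverse that is uniform in the positions of the holes (§4). It gives a Fredholm theory for one hole (§5), modelled on [LM]. A maximum principle shows that every tileable hole has an invertible operator (§6), and an index count identifies its exponent (§7). This replaces the exact formulas and the spanning-tree structure used in earlier work. Finally we move one hole at a time (§8), a strategy also used in [D].

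## 2. The operator without holes

Write $\langle z\rangle=2+|z|$, and put the origin in the interior of a face. Implied constants may depend on $\mathcal G$, on the shapes of the holes and on fixed exponents, but never on the positions $x_j$.

Let $d(z)=\min_{j\le n}\langle z-x_j\rangle$. Summing over vertices $y$,
$$\sum_y\frac{d(y)^{-s}}{\langle x-y\rangle}\lesssim\begin{cases}d(x)^{1-s},&1<s<2,\\ d(x)^{-1},&s>2,\end{cases}\qquad \sum_y\frac{d(y)^{-s}}{\langle x-y\rangle^2}\lesssim\frac{\log d(x)}{d(x)^{s}}\quad(1<s\le2).\tag{2.1}$$
For $n=1$ and $x_1=0$, split the sum into $|y|<|x|/2$, $|y-x|<|x|/2$ and the rest. In general use $d^{-s}\le\sum_j\langle\cdot-x_j\rangle^{-s}$.

Let $\eta_r$ be a $1/r$-Lipschitz cutoff, equal to $1$ for $|z|\le r$ and to $0$ for $|z|\ge2r$. Then $K(\eta_rf)-\eta_rKf$ is supported where $|w|\asymp r$, and is $O(r^{-1}\max_{b\sim w}|f(b)|)$.

A *flow* is a function on edges, oriented from white to black, with sum zero at each vertex. It has a *potential*: a function on faces whose increment across each edge is the flow.

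The next lemma is essentially known [KOS, KLRR].

**Lemma 2.1.** *There are $\theta_0$-periodic functions $U,U_1$ on black vertices and $(-\theta_0)$-periodic functions $V,V_1$ on white vertices, for a suitable choice of the zero $\theta_0$, such that:*

*(a) $KU=K(bU+U_1)=0$ and $VK=(wV+V_1)K=0$.*

*(b) Neither $U$ nor $V$ is a complex multiple of a real function.*

*(c) The average $K^{-1}$ of $K_\theta^{-1}$ over $\theta$ is a real two-sided inverse kernel of $K$, and*
$$K^{-1}(b,w)=\operatorname{Re}\frac{U(b)V(w)}{b-w}+O(|b-w|^{-2}).$$

*(d) The flow $V(w)K(w,b)U(b)$ has potential $\mu z+O(1)$ with $\mu\ne0$. The flow $\overline{V(w)}K(w,b)U(b)$ has bounded potential.*

*Proof.* For left and right null vectors $V,U$ of $K_{\theta_0}$ put
$$J(V,U)=\sum_{wb\in\mathcal G/\Lambda}V(w)K(w,b)U(b)\,\overrightarrow{wb}\in\mathbb C^2 .$$
After conjugation by $e^{i\xi\cdot z}$, the matrix $K_{\theta_0+\xi}$ is an analytic perturbation of $K_{\theta_0}$. Its first-order term on the null spaces is $i\xi\cdot J$. By the Schur complement formula, $P$ is to leading order a nonzero multiple of $\det(\xi\cdot J)$, and the singular part of the inverse is $(i\xi\cdot J)^{-1}$.

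If $P$ has two zeros, the null spaces are lines and the character $e^{i\theta_0\cdot v}$ is not real. In the nodal case $J$ is a pair $(J_1,J_2)$ of real $2\times2$ matrices with $\det(\xi\cdot J)$ definite. Then $J_1^{-1}J_2$ has non-real eigenvalues, so $J$ is diagonal in bases $(V,\bar V)$ and $(U,\bar U)$. This gives (b) in both cases.

By our choice of drawing, $J(V,U)$ is a multiple of $(1,\pm i)$. Conjugating if necessary and rescaling, we arrange $J(V,U)=\frac{|\Lambda|}{\pi}(1,i)$, where $|\Lambda|$ is the covolume. The function $w\mapsto\sum_bK(w,b)U(b)(b-w)$ is then annihilated by all left null vectors. This gives $U_1$, and $V_1$ is obtained likewise.

The singular part of $K_\theta^{-1}(b,w)$ consists of
$$e^{i\xi\cdot(b-w)}\,\frac{U(b)V(w)}{i\xi\cdot J(V,U)}$$
at $\theta=\theta_0+\xi$, and its conjugate at $-\theta_0-\xi$. Since $1/(2\pi z)$ is the fundamental solution of $\partial_x+i\partial_y$, these give the main term of (c). The amplitude of the remainder has $k$th derivatives $O(|\xi|^{-k})$. By dyadic decomposition it contributes $O\big(\sum_j4^{-j}\langle2^{-j}(b-w)\rangle^{-3}\big)=O(|b-w|^{-2})$.

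The first flow in (d) is periodic with mean $(1,i)/\pi$ per unit area, so $\mu=\pm i/\pi$. In the nodal case the second is periodic with mean zero. Otherwise it transforms by a nontrivial character, and so does its potential after adding a constant. ∎

By (b), on every disc of a sufficiently large fixed radius,
$$\max_b|\operatorname{Re}(\gamma U(b))|\asymp|\gamma|\qquad(\gamma\in\mathbb C),\tag{2.2}$$
and likewise for $V$.

If $Kf=0$ and $f\to0$ at infinity, then $f(b)=K^{-1}K(\eta_rf)(b)\to0$ as $r\to\infty$. So $f=0$; we call this *Liouville's theorem*. Together with (2.1), it shows that $K$ is a bijection from
$$\mathcal X=\{f:\ f=O(\langle b\rangle^{-1/2}),\ Kf\in\mathcal Y\}\quad\text{onto}\quad\mathcal Y=\{\rho:\ \rho=O(\langle w\rangle^{-3/2})\}.$$

## 3. Correlations are determinants

A *defect* is a pair $D=(O,S)$ of a finite set of vertices and a finite set of faces, with $|S|\equiv|O|\pmod2$. Its charge is $q(O)$. A *cut* for $S$ is a set of edges meeting the boundary of a face an odd number of times, with multiplicity, exactly when that face is in $S$.

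Let $K_D$ be $K$ with the signs reversed on a cut and with the rows and columns of $O$ deleted. Changing the cut only multiplies rows and columns by signs. A hole is regarded as a defect by choosing a face at each of its vertices, and letting $S$ be the sum of these faces modulo 2.

For a cycle $C$ of length $2k$, let $\sigma(C)$ be $(-1)^{k+1}$ times the product of its signs. The relative sign of two perfect matchings in a determinant is the product of $\sigma$ over the cycles of their symmetric difference.

Suppose that disjoint cycles $C_i$ avoiding a hole $O$ bound a disc or an annulus $\Sigma$. For the signs of $K_O$,
$$\prod_i\sigma(C_i)=(-1)^{\#\{\text{vertices inside }\Sigma\text{ and not in }O\}}.\tag{3.1}$$
For $O=\emptyset$, multiply the face conditions and use Euler's formula. The cut contributes the further factor $(-1)^{|S\cap\Sigma|}=(-1)^{|O\cap\Sigma|}$.

If $D$ has charge zero, take a finite cut and pair the white vertices of $O$ with its black vertices. Let $\Pi$ be the permutation matrix of this pairing, and put $\tilde K_D=K_D\oplus\Pi$. As in [FS], this differs from $K$ in finitely many entries. So $\tilde K_DK^{-1}$ is the identity on $\mathcal Y$ plus an operator of finite rank, and we define
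$$\omega(D)=|\det(\tilde K_DK^{-1})|.\tag{3.2}$$
This does not depend on the choices. It is nonzero exactly when $\tilde K_D$ is injective on $\mathcal X$.

By row operations, we get the same determinant if we keep all columns and merely replace each row $w\in O$ by the unit row of its partner. In particular,
$$\omega((O,\emptyset))=\big|\det[K^{-1}(b,w)]_{b,w\in O}\big|.\tag{3.3}$$

**Lemma 3.1.** *For a hole of charge zero, the limit (1.1) exists and equals (3.2).*

*Proof.* A unitary character of $N\Lambda$ corresponds to a grid $\Xi$ of $N^2$ values of $\theta$. Let $K_\Xi$ and $\tilde K_\Xi$ be the corresponding twists of $K$ and $\tilde K_O$ on $T_N$. Then
$$|\det K_\Xi|=\prod_{\theta\in\Xi}|P(\theta)|\le Z(T_N),\qquad K_\Xi^{-1}=N^{-2}\sum_{\theta\in\Xi}K_\theta^{-1}.$$

Suppose two matchings of $T_N\setminus O$ are homologous modulo 2. The noncontractible cycles of their symmetric difference then pair off into boundaries of annuli. Each of these annuli, and each disc bounded by one of the other cycles, has its interior vertices matched among themselves. By (3.1), the two matchings have the same sign.

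Hence $Z(T_N\setminus O)$ is the $\ell^1$ norm of the Fourier transform of $\Xi\mapsto\det\tilde K_\Xi$ over the four real characters. The same holds for $Z(T_N)$ and $\det K_\Xi$. With $\Delta=\det(\tilde K_OK^{-1})$, it therefore suffices to prove
$$\det\tilde K_\Xi-\Delta\det K_\Xi=o(Z(T_N))\quad\text{uniformly in }\Xi.\tag{3.4}$$

By continuity, assume that the grid points nearest to $\pm\theta_0$ are at distances $\epsilon_\pm>0$ from them. In the nodal case these are the same point. The other grid points contribute $K^{-1}+o(1)$ to each fixed entry of $K_\Xi^{-1}$. The nearest points contribute $o(1)$ plus two matrices of rank one, with entries $O(s_\pm)$, where $s_\pm=1/(N^2\epsilon_\pm)$. Thus
$$\det\tilde K_\Xi/\det K_\Xi=\Delta+o(1)+O(s_++s_-+s_+s_-).$$
Let $Q$ be the product of $|P|$ over the other grid points. Since $|\det K_\Xi|\asymp\epsilon_+\epsilon_-Q$ and $\epsilon_\pm\lesssim1/N$, the left side of (3.4) is $o(Z(T_N))+O(QN^{-3})$.

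The function $\nabla\log|P|$ has mean zero. At distance $t$ from a zero it is $O(t^{-1})$ and its derivative is $O(t^{-2})$. Comparing a Riemann sum with its integral shows that $\log Q$ has gradient $O(N\log N)$ under small shifts of the grid. A shift of size at most $1/(N\log N)$ makes both $\epsilon_\pm\gtrsim1/(N\log N)$, and changes $Q$ by a bounded factor. So $Q\lesssim(N\log N)^2Z(T_N)$, and (3.4) follows. ∎

## 4. A uniform approximate inverse

Fix defects $D_1,\dots,D_n$ of charges $q_j$, and exponents $a_j\in q_j/2+\mathbb Z$. Translate the defects by $x_j\in\Lambda$, far enough apart to be disjoint. Put
$$h(z)=\prod_j(z-x_j)^{a_j},\qquad H(z)=\prod_j\langle z-x_j\rangle^{a_j},\qquad\|f\|_s=\sup\frac{d^s|f|}{H}.$$

Choose a value of $h$ at every vertex. Consider the edges along which analytic continuation carries the chosen value to minus the chosen value. They form a cut for the faces containing those $x_j$ with $q_j$ odd. Changing it within bounded distance of the $x_j$ gives a cut for $\bigcup(D_j+x_j)$. Let $A$ be the resulting matrix. Away from the $x_j$, it is $K$ acting on functions with the monodromy of $h$.

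Every statement below has a *dual*. It is obtained by exchanging the colours and replacing $A,h,U,V$ by $A^\top,1/h,V,-U$.

For holomorphic $\phi$ with the monodromy of $h$, put
$$[\phi](b)=\operatorname{Re}\big(U(b)\phi(b)+U_1(b)\phi'(b)\big).$$
Taylor's formula and Lemma 2.1(a) give
$$A[\phi](w)=O(Md(w)^{-2})\quad\text{if }|\phi^{(k)}|\le Md^{-k}\text{ near }w\text{ for }k=0,1,2.\tag{4.1}$$

**Proposition 4.1.** *There are real kernels $\Gamma(b,w)$ and $\Gamma'(b,w)$, both of the form*
$$\operatorname{Re}\frac{h(b)U(b)V(w)}{h(w)(b-w)}+\frac{H(b)}{H(w)\langle b-w\rangle}\,O\Big(\frac1{d(b)}+\frac1{d(w)}+\frac1{\langle b-w\rangle}\Big),\tag{4.2}$$
*such that $A\Gamma=I+E$ and $\Gamma'A=I+E'$, with*
$$|E(w',w)|\lesssim\frac{H(w')}{H(w)}e(w',w),\qquad|E'(b,b')|\lesssim\frac{H(b)}{H(b')}e(b',b),$$
*where*
$$e(x,y)=\frac1{d(x)\langle x-y\rangle^2}+\frac1{d(x)^2\langle x-y\rangle}.$$

*Proof.* By duality it suffices to construct $\Gamma$. Put
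$$\mathcal C(b,w)=K^{-1}(b,w)+i\operatorname{Im}\Big(\frac{U(b)V(w)}{b-w}-\frac{U_1(b)V(w)}{(b-w)^2}\Big).$$
By Lemma 2.1, $\mathcal C(b,w)=U(b)V(w)/(b-w)+O(|b-w|^{-2})$. Also $K\mathcal C=I+i\tau$, with $\tau$ real and $\tau(w',w)=O(\langle w'-w\rangle^{-3})$. Define
$$\Gamma(b,w)=\operatorname{Re}\Big(\frac{h(b)}{h(w)}\,\mathcal C(b,w)+\frac{h'(b)}{h(w)}\,\frac{U_1(b)V(w)}{b-w}\Big).$$
Since $|h^{(k)}|\lesssim Hd^{-k}$, formula (4.2) holds. It implies the bound on $E$ when $d(w')$ is bounded.

Otherwise expand $h$ and $h'$ at $w'$. Put $t=V(w)/(w'-w)$, with $t=0$ if $w'=w$. Up to an error $O(e(w',w)H(w')/H(w))$, the entry $A\Gamma(w',w)$ equals
$$\operatorname{Re}\Big(\frac{h(w')}{h(w)}K\mathcal C(w',w)+\frac{h'(w')}{h(w)}\,t\sum_bK(w',b)\big((b-w')U(b)+U_1(b)\big)\Big).$$
The sum over $b$ vanishes. The first term is $\delta_{w'w}-\tau(w',w)\operatorname{Im}(h(w')/h(w))$. Finally,
$$\Big|\operatorname{Im}\frac{h(w')}{h(w)}\Big|\lesssim\frac{H(w')}{H(w)}\,\frac{|w'-w|}{d(w')}.$$
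This is trivial if $|w'-w|\ge d(w')/2$. Otherwise it holds because $h(w')/h(w)=\pm1+O(|w'-w|/d(w'))$. ∎

Let $\delta,\delta'\in(0,1)$. By (2.1),
$$\|\Gamma\rho\|_\delta+\|E\rho\|_2\lesssim\|\rho\|_{1+\delta}.\tag{4.3}$$
If $\|f\|_{\delta'}$ and $\|Af\|_{1+\delta}$ are finite, then
$$f=\Gamma'Af-E'f,\qquad|f|\lesssim H\big(d^{-\delta}\|Af\|_{1+\delta}+d^{-1}\|f\|_{\delta'}\big).\tag{4.4}$$
Indeed, the identity holds for $\eta_rf$, and at a fixed vertex the cutoff contributes $O(r^{-\delta'})\to0$. The inequality then follows from (2.1).

## 5. One defect

In this section $n=1$, $x_1=0$ and $A=K_D$. All exponents lie in $q/2+\mathbb Z$. A *solution* is a real function $f$ of polynomial growth with $Af=0$. A *dual solution* is such a function $g$ with $gA=0$.

**Lemma 5.1.** *Suppose that $Af$ has finite support and $f=O(|b|^{a+1-\delta'})$ for some $\delta'>0$. Then there is a unique $\gamma\in\mathbb C$ such that $f=[\gamma z^a]+O(|b|^{a-\delta})$ for all $\delta<1$.*

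*Proof.* Use $h=z^{a+1}$. The identity in (4.4) gives $f=O(|b|^a)$.

For large $r$ put $f_r=(1-\eta_r)f$. Then $Af_r$ is $O(r^{a-1})$ and is supported where $|w|\asymp r$. Let $r^2\le|b|\le8r^2$. By (4.2),
$$\Gamma'Af_r(b)=\operatorname{Re}(\gamma_rU(b)b^a)+O(|b|^a/r),\qquad\gamma_r=\sum_wV(w)w^{-a-1}Af_r(w).$$
Moreover
$$|E'f_r(b)|\lesssim|b|^{a+1}\sum_{|b'|\ge r}\frac{e(b',b)}{|b'|}\lesssim|b|^{a+1}\Big(\frac{\log|b|}{|b|^2}+\frac1{r|b|}\Big)\lesssim\frac{|b|^a}r.$$
The ranges of $b$ for $r$ and $2r$ overlap, so (2.2) gives $|\gamma_{2r}-\gamma_r|\lesssim1/r$. Thus $\gamma_{2^k}$ has a limit $\gamma$, and $u=f-[\gamma z^a]$ is $O(|b|^{a-1/2})$.

By (4.1), $Au=O(|w|^{a-2})$. Now (4.4) with $h=z^a$ gives $u=O(|b|^{a-\delta})$. Uniqueness follows from (2.2). ∎

We say that a solution has *order* $a$ if it has this expansion with $\gamma\ne0$. By repeated use of the lemma, a solution with no finite order decays faster than every power. We then assign it order $-\infty$. The same applies to dual solutions.

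**Lemma 5.2.** *Take $h=z^a$ and $0<\delta<1$.*

*(a) The finite orders of solutions are bounded below.*

*(b) Suppose $\|\rho\|_{1+\delta}<\infty$, and $\sum_wg(w)\rho(w)=0$ for every dual solution $g$ of order less than $-a$. Then $\rho=Af$ for some $f$ with $\|f\|_\delta<\infty$.*

*(c) Suppose no dual solution has finite order less than $-a$. Then for each $\gamma\in\mathbb C$ there is a solution $F_\gamma=[\gamma z^a]+O(|b|^{a-\delta})$.*

*Proof.* (a) By (4.4), solutions with $\|f\|_\delta<\infty$ satisfy $\|f\|_1\lesssim\|f\|_\delta$. Their unit ball is therefore compact, so they form a finite-dimensional space. Solutions of distinct finite orders are linearly independent.

(b) Let $\mathcal B$ be the Banach space with norm $\|\cdot\|_{1+\delta}$. Let $\mathcal R\subset\mathcal B$ consist of the elements $Af$ with $\|f\|_\delta<\infty$. By (4.3), $E$ is compact on $\mathcal B$ and $\mathcal R\supset(I+E)\mathcal B$. So $\mathcal R$ contains a closed subspace of finite codimension, and is closed.

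Let a continuous functional $\ell$ vanish on $\mathcal R$, and put $g(w)=\ell(\delta_w)$. Then $gA=0$ and $\sum|g|Hd^{-1-\delta}<\infty$. By (2.2), $g$ has order less than $-a$.

For $\rho'\in\mathcal B$, the function $E\rho'$ is the norm limit of its finite truncations. Hence $\ell(\rho')=-\ell(E\rho')=-\sum(gE)\rho'$. Taking $\rho'=\delta_w$ gives $g=-gE$. Thus $\ell(\rho)=\sum g\rho=0$, and the Hahn–Banach theorem gives $\rho\in\mathcal R$.

(c) Apply (b) to $\rho=A[\gamma z^a]$. It is annihilated by every rapidly decaying dual solution. ∎

**Definition.** A defect is *regular with exponent $a$* if it has no nonzero solution of order less than $a$, and no nonzero dual solution of order less than $-a$. Order $-\infty$ is included in both conditions.

For a regular defect, $F_\gamma$ is unique and real-linear in $\gamma$. Lemmas 5.2(b) and 5.1 also give a Green function $G_D$, with $AG_D(\cdot,w)=\delta_w$ and
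$$G_D(\cdot,w)=[\gamma(w)z^{a-1}]+O(|b|^{a-1-\delta})\qquad\text{for all }\delta<1.\tag{5.1}$$

## 6. Tileable holes are regular

Let $O$ be a tileable hole and $A=K_O$.

Let $\mathcal F$ be a finite set of faces of $\mathcal G$ whose complement has no finite component in the dual graph. Let $\mathcal H$ consist of the vertices and edges of $\mathcal G\setminus O$ that lie on faces of $\mathcal F$. Call a vertex of $\mathcal H$ *interior* if all its faces are in $\mathcal F$.

**Lemma 6.1.** *Give $\mathcal H$ any positive edge weights and the signs of $A$. The rank of the resulting matrix is the size of a maximum matching of $\mathcal H$. The columns of its interior black vertices are linearly independent.*

*Proof.* The rank is at most the size of a maximum matching. A perfect matching of $\mathcal G\setminus O$ restricts to a matching of $\mathcal H$ covering all interior vertices. Augmenting paths enlarge it to a maximum matching that still covers them. Let $T$ be the vertex set of that matching.

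A cycle of $\mathcal H$ encloses only faces of $\mathcal F$, so every vertex it encloses lies in $T\cup O$. By (3.1), all perfect matchings of $T$ contribute to the minor on $T$ with the same sign. That minor is therefore nonzero. ∎

The next lemma is related to the maximum principle in [KOS]. Here the two functions are allowed to vanish at vertices.

**Lemma 6.2 (maximum principle).** *Let $f$ be a solution and $g$ a dual solution. Let $\Phi$ be a potential of the flow $g(w)A(w,b)f(b)$, extended by zero to edges meeting $O$. Then no set $\{\Phi>t\}$ or $\{\Phi<t\}$ is finite and nonempty.*

*Proof.* Suppose $\{\Phi>t\}$ is finite and nonempty. Add the finite components of its complement, and call the result $\mathcal F$. Call an edge a *boundary edge* if it has a face of $\mathcal F$ on exactly one side. There $\Phi>t$ on the inner side and $\Phi\le t$ on the outer side, so $g(w)f(b)\ne0$.

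Replace $\Phi$ by $t$ outside $\mathcal F$. This multiplies the flow on each boundary edge by a number in $(0,1]$, and leaves it unchanged on the other edges of $\mathcal H$. Multiply the edge weights of $\mathcal H$ by the same numbers, obtaining a matrix $A'$.

Then $A'f=0$ and $gA'=0$. At an interior vertex the equation has not changed. Every other vertex lies on a boundary edge, and there we divide the conservation law of the new flow by the nonzero value of $g$ or $f$.

Now increase the weight of one boundary edge $wb$. Since $g(w)\ne0$, the vector $\delta_w$ is outside the column space of $A'$. Since $f(b)\ne0$, the vector $\delta_b$ is outside its row space. So the rank increases, contradicting Lemma 6.1. For $\{\Phi<t\}$, replace $f$ by $-f$. ∎

In particular, if $\Phi$ has a finite limit at infinity then it is constant, and it cannot tend to $\pm\infty$.

We also use Hall's theorem: a locally finite bipartite graph has a perfect matching if and only if every finite set of vertices of one colour has at least as many neighbours as elements.

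**Proposition 6.3.** *A hole is regular if and only if it is tileable.*

*Proof.* A violation of Hall's condition gives a nonzero finitely supported solution or dual solution. So regular holes are tileable. Conversely, let $O$ be tileable.

*Step 1: a solution $f$ of order $-\infty$ vanishes.* For any dual solution $g$ the flow decays rapidly. Its potential has a limit and is therefore constant, so $g(w)f(b)=0$ on every edge.

By Lemma 5.2(a) and the dual of (c), for some large $a'$ there are dual solutions with leading terms $\operatorname{Re}(\gamma V(w)w^{a'})$, for $\gamma=1$ and $\gamma=i$. Since $|V|$ takes finitely many values, $V(w)=0$ at every sufficiently distant neighbour $w$ of the support of $f$.

Consider the graph formed by the edges meeting that support. An infinite component would contain a ray such that the flow $VKU$ vanishes on all edges at its vertices. The potential of $VKU$ would be constant along the ray, contrary to Lemma 2.1(d). So all components are finite. The restriction of $f$ to any one of them is a finitely supported solution, and it vanishes by Lemma 6.1 with $\mathcal F$ large. The dual statement follows in the same way.

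*Step 2: if $f$ and $g$ have finite orders $a$ and $a'$, then the integer $s=a+a'$ is nonnegative.* Let $\gamma,\gamma'$ be their leading coefficients. Near $z$ the flow is
$$\tfrac12\operatorname{Re}\big(\gamma\gamma'z^s\,VKU\big)+\tfrac12\operatorname{Re}\big(\gamma\bar\gamma'z^a\bar z^{a'}\,\bar VKU\big)+O(|z|^{s-1/2}).$$
Sum by parts along a dual path of length $O(r)$ in an annulus $|z|\asymp r$, using Lemma 2.1(d). This gives
$$\Phi(y)-\Phi(x)=\operatorname{Re}\Big(\kappa\int_x^yz^s\,dz\Big)+O(r^{s+1/2}),\qquad\kappa=\tfrac12\mu\gamma\gamma'\ne0.$$
If $s\le-2$, then $\Phi$ is nonconstant and has a limit at infinity. If $s=-1$, going once around the origin shows that $\kappa$ is real, so $\Phi=\kappa\log|z|+O(1)$. Both conclusions contradict Lemma 6.2.

*Step 3.* By Lemma 5.2, solutions of finite order exist and there is a least such order $a$. Steps 1 and 2 show that $O$ is regular with exponent $a$. ∎

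We can now check that $m_\pm$ exist. The graph $\mathcal G$ satisfies Hall's condition, because $K$ has no finitely supported null vector. Let $U(b)\ne0$. If Hall's condition failed in $\mathcal G\setminus\{b\}$, there would be a finitely supported $g\ne0$ with $gK=t\delta_b$. Pairing with $U$ gives $t=0$, a contradiction. So $\{b\}$ is tileable. The white case is dual.

## 7. Several defects

From now on, *well separated* means that $R=\min_{i\ne j}|x_i-x_j|$ exceeds a suitable constant.

**Lemma 7.1.** *Let each $D_j$ be regular with exponent $a_j$, and let $0<\delta<1$. For all well separated positions,*
$$\|f\|_\delta\lesssim\|Af\|_{1+\delta}\quad\text{whenever }\|f\|_\delta<\infty.$$
*The union of the defects is then regular with exponent $\sum a_j$.*

*Proof.* If the estimate fails, there are configurations with $R\to\infty$ and functions $f_k$ with $\|f_k\|_\delta=1$ and $\|Af_k\|_{1+\delta}\to0$. By (4.4),
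$$d^\delta|f_k|/H\le o(1)+O(d^{\delta-1}).$$
So the supremum is attained within bounded distance of some $x_j$, and we may assume that $j$ is fixed.

Translate $x_j$ to $0$, and choose signs so that $A$ agrees with $K_{D_j}$ for $|z|\le R/2$. Divide $f_k$ by $\prod_{i\ne j}|x_i-x_j|^{a_i}$. A subsequence converges pointwise to a nonzero solution for $D_j$ that is $O(|b|^{a_j-\delta})$. This contradicts regularity.

The last assertion follows from the estimate and its dual. ∎

We need two *test defects*. By Lemma 2.1(b), choose $w_1,w_2$ with $V(w_1),V(w_2)$ independent over $\mathbb R$, and put $D^+=(\{w_1,w_2\},\emptyset)$.

This defect has charge $2$ and is regular with exponent $-1$. Indeed, by Liouville's theorem a solution of order less than $-1$ has the form $\sum\rho_iK^{-1}(\cdot,w_i)$ with $\rho_i$ real. Its decay forces $\sum\rho_iV(w_i)=0$, so it vanishes. A dual solution of order less than $1$, extended by zero, equals $\operatorname{Re}(\gamma V)$ by the same theorem. Its vanishing at $w_1$ and $w_2$ forces $\gamma=0$.

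Dually, we get $D^-=(\{b_1,b_2\},\emptyset)$, with charge $-2$ and exponent $1$. By (3.3) and Lemma 2.1(c),
$$\omega\big((D^++x)\cup D^-\big)\sim\big|\operatorname{Im}(U(b_1)\overline{U(b_2)})\,\operatorname{Im}(V(w_1)\overline{V(w_2)})\big|\;|x|^{-2}.\tag{7.1}$$

**Lemma 7.2.** *A regular defect of charge $q$ has exponent $a=-q/2$.*

*Proof.* First let $a=0$. Then $q$ is even and the cut can be taken finite. The operator $K_D$ arises from the bijection $K:\mathcal X\to\mathcal Y$ by a finite-rank change and by deleting the rows and columns of $O$. Its index is therefore $q$. It is bijective by regularity and Lemma 5.2(b), so $q=0$.

In general, take two copies of $D$ and $2|a|$ test defects of exponent $-\operatorname{sgn}a$. A well separated union is regular with exponent $0$, and has charge $2q+4a$. ∎

Now let all the $D_j$ be regular and well separated, so that $a_j=-q_j/2$. Let $G$ be the Green function of their union. Put
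$$R_j=\min_{i\ne j}|x_i-x_j|,\qquad\mathcal E_j=\sum_{i\ne j}\frac{q_i}{2(x_j-x_i)}.$$

**Proposition 7.3.** *Let $x_1=0$ and $D=D_1$. Choose signs so that $A$ agrees with $K_D$ for $|z|\le R_1/2$. For fixed $b,w$ and $0<\delta<1$,*
$$G(b,w)=G_D(b,w)-F_{\gamma(w)\mathcal E_1}(b)+O(R_1^{-2\delta}).$$

*Proof.* Write $r=R_1$, $a=a_1$, $\gamma=\gamma(w)$ and $\mathcal E=\mathcal E_1$. Divide $h$ and $H$ by constants so that $H\asymp\langle z\rangle^a$ for $|z|\le r/2$ and $h=z^ak(z)$, where
$$k(z)=\prod_{j\ne1}(1-z/x_j)^{a_j}=1-\mathcal Ez+O(|z|^2/r^2)\qquad(|z|\le r/2).$$
Define
$$f_0=[\gamma z^{a-1}k]+\eta_{r/8}\big(G_D(\cdot,w)-[\gamma z^{a-1}]\big)-\eta_{r/8}\big(F_{\gamma\mathcal E}-[\gamma\mathcal Ez^a]\big).$$
For $|z|\le r/8$ this equals
$$G_D(\cdot,w)-F_{\gamma\mathcal E}+[\gamma z^{a-1}(k-1+\mathcal Ez)].\tag{7.2}$$
Put $u=G(\cdot,w)-f_0$. By (4.1), (5.1) and Lemma 5.2(c),
$$|Au|\lesssim\begin{cases}\langle z\rangle^{a-1}r^{-2},&|z|\le r/10,\\ r^{a-2-\delta},&r/10\le|z|\le r/3,\\ Hd^{-2}r^{-1},&|z|\ge r/3.\end{cases}$$
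Thus $\|Au\|_{1+\delta}\lesssim1/r$, and Lemma 7.1 gives $\|u\|_\delta\lesssim1/r$.

Now use the norms of the single defect $D$. Cutting off $u$ by $\eta_{r/30}$ adds $O(r^{a-2-\delta})$ to $Au$ where $|z|\asymp r$. Hence
$$\|K_D(\eta_{r/30}u)\|_{2-\delta}\lesssim r^{-1-\delta}+r^{-2\delta}\lesssim r^{-2\delta}.$$
Apply Lemma 7.1 with $n=1$ and with $1-\delta$ in place of $\delta$. It gives $u(b)=O(r^{-2\delta})$. The last term of (7.2) is $O(r^{-2})$ at $b$. ∎

**Proof of Theorem B.** Multiply the weight of $wb$ by $1+t$, with $t>0$ small. The proof of Lemma 3.1 still applies, and the determinant is multiplied by $1+tA(w,b)G(b,w)$. So the limiting probability of the edge is $A(w,b)G(b,w)$.

Apply Proposition 7.3 with an additional empty defect placed next to the edge. For that defect $G_D=K^{-1}$, $\gamma(w)=V(w)$ and $F_\gamma=\operatorname{Re}(\gamma U)$. ∎

## 8. Proof of Theorem A

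Fix $\frac12<\delta<1$. A *neutral list* is a list $\mathbf D=(D_1,\dots,D_n)$ of regular defects with total charge zero. For well separated positions $\mathbf x$ their union is regular with exponent $0$. So its correlation $\omega(\mathbf x)$ is positive.

### Moving one defect

**Lemma 8.1.** *For fixed $v\in\Lambda$, replacing $x_j$ by $x_j+v$ changes $\log\omega(\mathbf x)$ by*
$$\operatorname{Re}(q_jv\,\mathcal E_j)+O(R_j^{-2\delta}).$$

*Proof.* We first show that the change has the form
$$\lambda+\operatorname{Re}(p\,\mathcal E_j)+O(R_j^{-2\delta}),\tag{8.1}$$
where $\lambda\in\mathbb R$ and $p\in\mathbb C$ depend only on $D_j$ and $v$.

Take $x_j=0$ and $q_j\ge0$; for $q_j<0$ exchange rows and columns. Let $\tilde K$ and $\tilde K'$ be the matrices in (3.2) before and after the move. Choose cuts that differ by a fixed finite set. Pair the black vertices of $D_j$ with white vertices of $D_j$. Pair its remaining $q_j$ white vertices with the same distant vertices before and after the move, and keep all other pairs unchanged.

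After a fixed permutation of finitely many rows of $\tilde K'$, the difference $\tilde K'-\tilde K$ is a fixed finite matrix supported near $0$. The ratio of the correlations is
$$\big|\det\big(I+(\tilde K'-\tilde K)\tilde K^{-1}\big)\big|,\qquad\tilde K^{-1}=G\oplus\Pi^{-1}.$$
This is the absolute value of a fixed real polynomial in finitely many entries of $G$. By Proposition 7.3 it equals $|\kappa+\operatorname{Re}(\kappa'\mathcal E_j)+O(R_j^{-2\delta})|$, with $\kappa,\kappa'$ depending only on $D_j$ and $v$. The same argument bounds the reciprocal ratio, so $\kappa\ne0$. This proves (8.1).

Next consider $D^+$ in the list $(D^+,D^-)$, with $v\ne0$. Take $y\in\Lambda$ with $|y|>2|v|$, and move $D^+$ from $My$ to $M(y+v)$ in $M$ steps. Comparing (8.1) with (7.1) gives
$$M\lambda-\operatorname{Re}\Big(\frac pv\log\Big(1+\frac vy\Big)\Big)=-2\operatorname{Re}\log\Big(1+\frac vy\Big)+o(1)\qquad(M\to\infty).$$
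So $\lambda=0$ and, as $y$ is arbitrary, $p=2v$. Similarly, $\lambda=0$ and $p=-2v$ for $D^-$.

For a general $D$ of charge $q$, form a neutral list from two copies of $D$ followed by a nonempty list of test defects. Place it at $M\mathbf y$, and translate each member by $v$ in turn. The correlation returns to its original value. Since $\sum_jq_j\mathcal E_j=0$, we get
$$0=2\lambda+M^{-1}\operatorname{Re}\big((p-qv)(\mathcal E_1(\mathbf y)+\mathcal E_2(\mathbf y))\big)+O(M^{-2\delta}).$$
Hence $\lambda=0$, and the real part vanishes for every $\mathbf y$. By placing one test defect much closer to $y_1$ than all the other points, we can make $\mathcal E_1+\mathcal E_2$ point arbitrarily close to any direction. So $p=qv$. ∎

### Summing the moves

Put
$$\mathcal L(\mathbf x)=\log\omega(\mathbf x)-\tfrac12\sum_{i<j}q_iq_j\log|x_i-x_j|.$$
By Lemma 8.1, moving $x_j$ by plus or minus a basis vector of $\Lambda$ changes $\mathcal L$ by $O(R_j^{-2\delta})$.

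Fix a basis vector $v$, and order the points by their projections on $v$. For very large $M$, move the last point $nM$ steps in direction $v$, then the previous point $(n-1)M$ steps, and so on. After $k$ steps the moving point is at distance $\gtrsim R+k$ from all the others. So the total change in $\mathcal L$ is $O(R^{1-2\delta})$.

The points end within distance $o(M)$ of $Mv,2Mv,\dots,nMv$, in some order. Any two such configurations can be joined by $O(M)$ steps during which all distances are $\gtrsim M$. This changes $\mathcal L$ by $O(M^{1-2\delta})$.

Letting $M\to\infty$, we find that configurations with separations $R$ and $R'$ satisfy
$$|\mathcal L(\mathbf x)-\mathcal L(\mathbf x')|\lesssim R^{1-2\delta}+R'^{\,1-2\delta}.$$
Hence there is a constant $C(\mathbf D)>0$ such that, uniformly in the positions,
$$\omega(\mathbf x)=C(\mathbf D)\prod_{i<j}|x_i-x_j|^{q_iq_j/2}\,\big(1+O(R^{1-2\delta})\big).\tag{8.2}$$

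### Factoring the constant

If $D$ and $D'$ have charge zero, then (3.2) and the decay of $K^{-1}$ give
$$\omega(D\cup(D'+x))\to\omega(D)\,\omega(D')\qquad(x\to\infty).$$
Apply this to well separated placements of two neutral lists. The Coulomb factor between the two lists tends to $1$. Since (8.2) is uniform, it follows that
$$C(\mathbf D,\mathbf D')=C(\mathbf D)\,C(\mathbf D').\tag{8.3}$$

By (8.2), the limit $c_0^2$ in (1.2) exists and equals $C(m_+,m_-)$. For a regular defect $D$ of charge $q$, define
$$c(D)=c_0^{-|q|}\,C(D,m_\mp,\dots,m_\mp),$$
using the $|q|$ monomers that make the list neutral. Then $c(m_\pm)=c_0$, and $c(D)=\omega(D)$ if $q=0$. For a neutral list, (8.3) gives
$$\prod_jc(D_j)=c_0^{-\sum|q_j|}\,C(\mathbf D)\,C(m_+,m_-)^{\frac12\sum|q_j|}=C(\mathbf D).$$

Now take any list of regular defects at well separated positions. Neutralize it with monomers at $Mv,2Mv,\dots$. Apply (8.2) twice: once treating the $D_j$ separately, and once treating their union as one regular defect. Letting $M\to\infty$ gives
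$$c\Big(\bigcup_j(D_j+x_j)\Big)=\prod_jc(D_j)\prod_{i<j}|x_i-x_j|^{q_iq_j/2}\,\big(1+O(R^{1-2\delta})\big).\tag{8.4}$$

By Proposition 6.3, $c(O)$ is defined and positive for every tileable hole. Put $c(O)=0$ for all other holes. A violation of Hall's condition persists on large tori, and after distant holes are added. So $c=\omega$ for all holes of charge zero, and (8.4) holds for all holes.

By (8.4) and induction on $|q(O)|$, the first limit in (1.2) exists and gives $\omega(O)=c(O)$. Taking $\delta$ close to $1$ in (8.4) proves Theorem A. ∎

## 9. Proof of Theorem C

For the honeycomb all edge entries of $K$ are $1$, and $P=1+e^{i\theta_1}+e^{i\theta_2}$ satisfies (L). By threefold symmetry, the regular drawing is the one required in §1.

Index the unit segments of a horizontal lattice line by $\mathbb Z$. Let $w_x$ be the unit triangle above segment $x$, and $b_x$ the one below it. Fourier inversion gives the sine kernel (see [K]):
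$$K^{-1}(b_y,w_x)=(-1)^{y-x}s(y,x),\qquad s(y,x)=\frac1{2\pi}\int_{-\pi/3}^{\pi/3}e^{i(y-x)\phi}\,d\phi.$$

For disjoint finite sets $X,Y\subset\mathbb Z$, let $\omega(X,Y)$ be the correlation of $\{w_x\}_{x\in X}\cup\{b_y\}_{y\in Y}$. A row of removed unit triangles forces the lozenges in the triangle that it spans. So the correlation of the fern is $\omega(X,Y)$.

Suppose $|X|=|Y|=m$, and write $X\cup Y=\{t_1<\dots<t_{2m}\}$. Let $\mathcal I$ be the set of integers in the open intervals $(t_{2i-1},t_{2i})$. The edges $w_tb_t$ with $t\in\mathcal I$ form a cut. Using the row-replacement form of (3.2), we obtain
$$\omega(X,Y)=2^{-m}\,\big|\det[\,2s(y,x)-\delta_{yx}\,]_{y\in Y\cup\mathcal I,\ x\in X\cup\mathcal I}\big|.\tag{9.1}$$

The next lemma is a honeycomb counterpart of the exactness lemma of [C5].

**Lemma 9.1.** *The quantity $\omega(X,Y)\prod_{x\in X,y\in Y}|x-y|$ depends only on $X\cup Y$.*

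*Proof.* First let $|X|=|Y|=m$. Work with matrices indexed by a large finite interval, and replace $2s$ in (9.1) by $\lambda s$ with $\lambda$ generic. By the Schur complement formula, the determinant becomes
$$\pm\lambda^m\det(I-\lambda s_{\mathcal I\mathcal I})\det[\rho(y,x)]_{y\in Y,x\in X},\qquad\rho=Ts,\quad T=(I-\lambda s1_{\mathcal I})^{-1}.$$
If $M$ is multiplication by the coordinate, then $[M,\rho]=T[M,s]T^\top$. Put $\zeta=e^{i\pi/3}$, and let $\alpha,\beta$ be the images under $T$ of the functions $\zeta^t,\zeta^{-t}$. These depend only on $X\cup Y$, and
$$\rho(y,x)=\frac{\alpha(y)\beta(x)-\beta(y)\alpha(x)}{2\pi i\,(y-x)}.$$
Okada's form of the Cauchy identity [O] now gives
$$\big|\det[\rho(y,x)]\big|\prod_{x,y}|x-y|=(2\pi)^{-m}\,\big|\det[\,t^k\alpha(t)\ \big|\ t^k\beta(t)\,]_{t\in X\cup Y,\ 0\le k<m}\big|.\tag{9.2}$$
To verify this, replace the powers $t^k$ by the Lagrange polynomials $\ell_x$ with nodes $X$. The determinant on the right becomes
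$$\pm\prod_{x\ne x'}|x-x'|\cdot\det\big[(\alpha(x)\beta(y)-\beta(x)\alpha(y))\,\ell_x(y)\big],$$
and substituting the product formula for $\ell_x(y)$ gives (9.2). Its right side depends only on $X\cup Y$. Let $\lambda\to2$.

For the general case, put $q_t=1$ on $X$ and $q_t=-1$ on $Y$. An equivalent claim is that
$$\hat\omega(X,Y)=\omega(X,Y)\prod_{t<t'}|t-t'|^{-q_tq_{t'}/2}$$
depends only on $X\cup Y$. Let $L=|X\cup Y|$. Add monomers at $N,2N,\dots,LN$, coloured so that the total charge is zero. By Theorem A, $\hat\omega$ of the enlarged configuration tends to $c_0^L\hat\omega(X,Y)$ as $N\to\infty$. By the first case, it does not depend on the colouring. ∎

Let $c_L$, for $L\ge1$, be the quantity in Lemma 9.1 when $X\cup Y$ is an interval of length $L$. It remains to compute it.

**Even $L=2m$.** Take $|X|=|Y|$, so that $\mathcal I$ is empty and $T=I$. The determinant on the right of (9.2) is a confluent Vandermonde determinant. Its modulus is $(0!\,1!\cdots(m-1)!)^2\,|\zeta-\zeta^{-1}|^{m^2}$. Thus
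$$c_L=(2\pi)^{-m}\,3^{m^2/2}\,\mathsf G(m+1)^2,$$
as required.

**Odd $L$.** Take $X=\{1,\dots,L\}$ and $Y=X+r$. Theorem A gives $\omega(X,Y)\sim c_L^2\,r^{-L^2/2}$.

By (9.1), $2^L\omega(X,Y)$ is the modulus of an $r\times r$ Toeplitz determinant. Its symbol is $e^{-iL\phi}$ for $|\phi|<\pi/3$ and $-e^{-iL\phi}$ elsewhere. Up to a unimodular constant, this is a product of two pure Fisher–Hartwig jumps, at $z_{1,2}=e^{\pm i\pi/3}$, both with parameter $\beta=-L/2$.

We use Ehrhardt's theorem [E], stated in [DIK, Theorem 1.1]. For two pure jumps with non-integer parameters satisfying $|\operatorname{Re}(\beta_1-\beta_2)|<1$, the determinant is asymptotic to
$$r^{-\beta_1^2-\beta_2^2}\,|z_1-z_2|^{2\beta_1\beta_2}\prod_{j=1}^2\mathsf G(1+\beta_j)\,\mathsf G(1-\beta_j).$$
Therefore
$$c_L^2=2^{-L}\,3^{L^2/4}\,\mathsf G(1+L/2)^2\,\mathsf G(1-L/2)^2 .$$
The recurrence for $\mathsf G$ and Euler's reflection formula give $|\mathsf G(1-L/2)|=\pi^{-L/2}\,\mathsf G(1+L/2)$ for odd $L$. Hence $c_L=3^{L^2/8}(2\pi)^{-L/2}\,\mathsf G(1+L/2)^2$. ∎
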